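# Many-agent convex optimization at the bit cost of one average

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many bits $N$ agents must send over a shared channel to minimize, to accuracy $\varepsilon$, the average of their private convex Lipschitz costs in dimension $d$. Averaging $N$ vectors is a special case and requires on the order of $Nd\log(1/\varepsilon)$ bits. The best protocols known for general costs spend a further factor of $d$. We show that this factor disappears once there are enough agents. We propose a strategy in which one-bit *differential randomized quantizers* steer a public predictor of each agent's subgradient, and full vectors are sent only rarely. With $L=\log_2(Nd/\varepsilon)$, the strategy uses $O(dL(N+d\log d+L))$ bits, with no smoothness, strong convexity or similarity assumption. The bit complexity is therefore $\Theta(Nd\log(1/\varepsilon))$ whenever $N\ge d\log_2 d$ and $2^{-N}\le\varepsilon\le(4Nd)^{-4}$.

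## I. Introduction

In federated learning and in sensor networks, many devices fit a common model to data that they keep locally. Transmitting is usually far more expensive for these devices than listening or computing. It is therefore natural to ask how many bits they must transmit in total to solve

$$
\min_{w\in\mathcal W}\ J(w)\triangleq\frac1N\sum_{k=1}^N J_k(w),\tag{1}
$$

where $\mathcal W\subset\mathbb R^d$ is a known convex set and the convex cost $J_k$ is known only to agent $k$. We work in the *broadcast*, or *blackboard*, model, in which each transmitted bit is heard by everyone and counted once. Equivalently, we count the uplink of a federated system whose downlink is free.

The question goes back to Tsitsiklis and Luo [2]. Alistarh and Korhonen [3] showed that about $Nd\log(1/\varepsilon)$ bits are needed even when (1) merely asks for the average of $N$ vectors. They asked when this threshold can be attained, and how the cost depends on the condition number. For general convex costs, the best bound known to us is $O(Nd^2L\log d)$, due to Ghadiri et al. [4, Theorem 1.13]. Here and throughout,

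$$L\triangleq\log_2(Nd/\varepsilon).$$

The extra factor of $d$ has a simple origin. A cutting-plane method makes about $dL$ cuts, and each cut needs a vector from every agent.

In this work, we show that the number of agents enters *additively*, and that

$$O\big(NdL+d^2L\log d+dL^2\big)$$

bits suffice. For $N\ge d\log_2 d$, this closes the gap in the broadcast model up to a constant factor, over the range of accuracies stated in the abstract.

Our strategy shares features with the mechanism that Nassif et al. [1] use to keep the bit rate of adaptive decentralized learning bounded. There, sender and receivers share a predictor, and only an unbiased random quantization of a correction is sent. The resolution follows the size of the correction, and a small mixing parameter absorbs the relative quantization noise. We keep shared predictors of the agents' subgradients at the solution. The difficulty is that subgradients of nonsmooth costs can jump, so prediction errors need not become small. We show that a jump is itself useful, because it provides a direction in which to shrink the uncertainty about the minimizer.

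Sec. II describes the predictors and the quantizer. Sec. III presents the strategy and discusses earlier work. The results are stated in Sec. IV, interpreted in Sec. V, and proved in the appendices.

**Notation:** The Euclidean norm is $|\cdot|$, and $t_+=\max\{t,0\}$. The projection onto $\mathcal W$ is $\Pi$. The relative entropy in nats is $D(\cdot\Vert\cdot)$. The symbols $O(\cdot)$ and $\Theta(\cdot)$ hide absolute constants only.

## II. Predictors and randomized quantizers

### A. Log-concave predictors

A predictor will be a log-concave density known to all agents. Its mean is the prediction, and its spread sets the resolution. We use two standard facts.

**Property 1 (Tails and spread).** *There is an absolute constant $c\ge1$ such that every zero-mean random vector $x$ with a log-concave density satisfies*

$$
\mathbb E\exp\!\Big(\frac{\vartheta(x)}{c\,\mathbb E\vartheta(x)}\Big)\le2,\tag{2}
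$$

$$
\mathbb E\langle g,x\rangle_+\ge\tfrac18\big(\mathbb E\langle g,x\rangle^2\big)^{1/2},\tag{3}
$$

*for every nonzero seminorm $\vartheta$ and every vector $g$.*

Inequality (2) is Borell's lemma [12, Sec. 2.4]. It implies $\mathbb E\vartheta^2\le2c^2(\mathbb E\vartheta)^2$. For (3), recall that a log-concave density on $\mathbb R$ with unit variance is bounded by $1$ [13, Lemma 5.5]. Its first absolute moment is then at least $1/4$, and half of this comes from the positive part when the mean is zero.

A *penalty* is a finite, convex, positively homogeneous function $\theta$ on $\mathbb R^d$. Let $\pi$ be a log-concave density with mean $\bar x$. We call $\theta$ *admissible* for $\pi$ if

$$\mathbb E_\pi\max\{\theta(x-\bar x),\theta(\bar x-x)\}\le32c.$$

*Applying* $\theta$ to $\pi$ means replacing $\pi$ by

$$
\pi^+(x)\propto\pi(x)\,e^{-\mu\theta(x-\bar x)},\qquad \mu\triangleq\frac1{192\,(32c^2)^2}.\tag{4}
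$$

The new density is log-concave and has the same support. For a distribution $U$, we write $\theta[U]=\mathbb E_U\theta(x-\bar x)$, where $\bar x$ is the mean of the predictor being updated.

**Lemma 1 (Effect of one update).** *If $\theta$ is admissible for $\pi$ and $D(U\Vert\pi)<\infty$, then*

$$
D(U\Vert\pi^+)-D(U\Vert\pi)\le\mu\Big(\theta[U]-\theta[\pi]+\frac1{32}\Big).\tag{5}
$$

*Proof.* Let $\varphi=\theta(x-\bar x)-\theta[\pi]$. The left side of (5) equals $\mu\mathbb E_U\varphi+\ln\mathbb E_\pi e^{-\mu\varphi}$.

The function $\vartheta(x)=\max\{\theta(x),\theta(-x)\}$ is a seminorm that dominates $|\theta|$. With $\lambda=1/(32c^2)$, inequality (2) gives $\mathbb E_\pi e^{\lambda|\varphi|}\le2e\le6$. Since $\mathbb E_\pi\varphi=0$ and $\mu\le\lambda$, the exponential series gives

$$\mathbb E_\pi e^{-\mu\varphi}\le1+6(\mu/\lambda)^2=1+\mu/32.\qquad\blacksquare$$

### B. A one-bit quantizer

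Corrections to a predictor enter (4) only through inner products. One bit is enough to convey such a correction without bias.

**Lemma 2 (Unbiasedness and relative noise).** *Let $x$ be a zero-mean random vector with a public covariance matrix. Using shared randomness, an agent holding a vector $v$ with $|v|\le1$ can send one bit from which everyone forms a vector $\mathcal Q(v)$ such that*

$$
\mathbb E\,\mathcal Q(v)=v,\qquad \mathbb E_x\langle\mathcal Q(v),x\rangle^2=4\,\mathbb E|x|^2\ \text{ for every outcome of }\mathcal Q(v).\tag{6}
$$

*Proof.* Let $V$ be a public orthogonal matrix whose columns are eigenvectors of the covariance. Let $\xi$ be shared and uniform on $\{\pm1\}^d$.

The set of vectors $\mathbb E[\chi(\xi)\xi]$, with $\chi$ ranging over functions into $[-1,1]$, is convex and compact. Its support function is $u\mapsto\mathbb E|\langle\xi,u\rangle|$. This is at least $|u|/\sqrt3$, by Hölder's inequality and the bound $\mathbb E\langle\xi,u\rangle^4\le3|u|^4$. Hence some $\chi$ satisfies $\mathbb E[\chi(\xi)\xi]=V^\top v/2$.

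The agent sends a random sign $\beta$ with conditional mean $\chi(\xi)$, and everyone sets $\mathcal Q(v)=2\beta V\xi$. The first identity in (6) is immediate. The second holds because the coordinates of $V^\top x$ are uncorrelated. ∎

## III. Convex optimization with one-bit corrections

### A. The strategy

We take $\mathcal W$ inside the unit ball and each $J_k$ to be $1$-Lipschitz (Assumption 1 below). Agent $k$ first extends its cost to $\mathbb R^d$ by

$$f_k(w)=\min_{x\in\mathcal W}\{J_k(x)+|w-x|\}.$$

This function is convex and $1$-Lipschitz, and it equals $J_k$ on $\mathcal W$. Since $|w-x|\ge|\Pi w-x|$ for $x\in\mathcal W$, it also satisfies $f_k(w)\ge J_k(\Pi w)$. A minimizer $w^o$ of (1) therefore minimizes $F=\sum_kf_k$ on $\mathbb R^d$, and there are subgradients

$$
g_k^o\in\partial f_k(w^o),\qquad |g_k^o|\le1,\qquad \sum_kg_k^o=0.\tag{7}
$$

The strategy uses the parameters

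$$
\delta=\Big(\frac{\varepsilon}{C_1Nd^2}\Big)^2,\quad K=32d\ln\frac2\delta,\quad R=16c\sqrt d\,(K+1),\quad W=N+d\log_2d+L,\tag{8}
$$

where $C_1$ is a large absolute constant.

**Public quantities.** The state consists of a predictor $p$ of $w^o$ and a predictor $q_k$ of $g_k^o$ for each $k$. All of them start uniform on the ball of radius $2$. Their means are $\bar w$ and $\bar g_k$. The predictor $p$ defines a pair of dual norms:

$$
B=\tfrac1{16}\operatorname{Cov}(p)^{1/2},\qquad\|u\|=|B^{-1}u|,\qquad\|g\|_*=|Bg|\le|g|/8.\tag{9}
$$

The resolution of agent $k$, the total resolution and the imbalance of the predictions are

$$
s_k=\mathbb E_{q_k}\|g-\bar g_k\|_*,\qquad s=\sum_ks_k,\qquad r=\sum_k\bar g_k.
$$

**Private quantities.** Agent $k$ subtracts the predicted slope from its cost and considers

$$h_k(u)=f_k(\bar w+u)-\langle\bar g_k,u\rangle.$$

The subgradients of $h_k$ are prediction errors. Let $v_k^-$ be a minimizer and $v_k^+$ a maximizer of $h_k$ on $\{\|u\|\le1\}$. The agent picks $g_k^\pm\in\partial h_k(v_k^\pm)$ such that

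$$
\langle g_k^-,v_k^-\rangle=-\|g_k^-\|_*,\tag{10}
$$

which is possible by the optimality condition at $v_k^-$. These choices follow a fixed rule that depends only on $f_k$, $p$ and $q_k$. The agent's *activity* is

$$
m_k=s_k+e_k+j_k,\qquad e_k=\|g_k^-\|_*,\qquad j_k=\|g_k^+-g_k^-\|_*.\tag{11}
$$

We write $m=\sum_km_k$. By (9), $m_k\le(4+3+2)/8<2$.

**Updates.** There are three kinds of step.

- *Balancing step for agent $k$.* Let $u=B^2r/\|r\|_*$, so that $\|u\|=1$ and $\langle u,r\rangle=\|r\|_*$. Everyone applies to $q_k$ the penalty
$$\theta(x)=\langle u,x\rangle/s_k.\tag{12a}$$

- *Short step by agent $k$.* The agent sends $Q=\mathcal Q(B^{-1}v_k^-)$, using Lemma 2 for the random vector $B(g-\bar g_k)$ with $g\sim q_k$. Everyone applies to $q_k$ the penalty
$$\theta(x)=\frac{3\langle Q,Bx\rangle+\|x\|_*}{4s_k}.\tag{12b}$$

- *Long step by agent $k$.* The agent forms the two vectors $z^\pm=B\big(g_k^\pm+\frac{s_k}{s}r\big)/m_k$. It rounds each coordinate toward zero to a multiple of $1/(32R\sqrt d)$ and sends the results $\hat z^\pm$. Everyone applies to $p$ the penalty
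$$\theta(y)=\max\{\langle\hat z^-,B^{-1}y\rangle,\langle\hat z^+,B^{-1}y\rangle\}.\tag{12c}$$

At each iteration, the first applicable rule below is followed.

1. If $\|r\|_*>s$, draw $k$ with probability $s_k/s$ and make a balancing step.
2. If $m_k\le48N\delta$ for every $k$, stop and output $\Pi\bar w$.
3. Otherwise, let $Z=s+m/W$. Make a short step by agent $k$ with probability $s_k/Z$, or a long step by agent $k$ with probability $m_k/(WZ)$.

### B. Scheduling over the shared channel

Rules 2 and 3 depend on the private activities, and polling all agents before every one-bit message would be too expensive. We therefore run the strategy in *frames*, each with fresh randomness.

**(a) Tentative steps.** Every agent sends a flag indicating whether $m_k\le48N\delta$. The agents then make up to $N$ steps. Whenever Rule 3 applies, they make a short step, with $k$ drawn publicly with probability $s_k/s$. A step that changes $q_k$ changes no activity other than $m_k$, so only agent $k$ refreshes its flag. The sequence ends early if Rule 2 applies.

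**(b) Objections.** For each tentative short step, the agents share an exponential variable $T_0$ of rate $1$. Agent $k$ privately draws an exponential variable $T_k$ of rate $m_k/(Ws)$, evaluated just before that step. It *objects* to the step if $T_k<T_0$.

To locate the first objection, a counter is set to $N+1$. Each agent in turn lowers it to the index of its own first objection, if that is smaller. The agent sends one bit per decrement, followed by a closing bit.

**(c) Resolution.** If nobody objects, all tentative steps are retained, and the agents stop if Rule 2 applies. Otherwise, the first step that drew an objection and all later steps are discarded, and one long step is made instead.

Its sender is found as follows. Starting from $\hat m=\delta$, each agent in turn doubles $\hat m$ until $\hat m\ge m_k$, sending one bit per doubling and a closing bit. Agents are then drawn publicly, uniformly and with replacement. A drawn agent $k$ accepts with probability $m_k/\hat m$ and announces its decision with one bit. The first agent to accept is the sender.

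Appendix B shows that the retained steps follow Rules 1–3 exactly.

### C. Related work

For two agents, Tsitsiklis and Luo [2] quantized the center-of-gravity method and obtained a bound quadratic in $d$. Vempala, Wang and Woodruff [5] studied linear systems, regression and linear programming with many agents. Ghadiri et al. [4] obtained bounds of the form $Nd+d^2$ for least squares and $Nd^{3/2}+d^2$ for linear programming, up to word length and logarithmic factors. Those two bounds hold even with point-to-point links.

For general convex costs, [4] builds on the method of Dong et al. [6]. It uses $O(\sum_kd_k^2L\log d)$ broadcast bits when $J_k$ depends on $d_k$ coordinates. With full supports, this is the bound quoted in Sec. I.

For smooth strongly convex costs with condition number $\kappa$, quantized gradient methods need about $Nd\kappa\log(1/\varepsilon)$ bits, up to logarithmic factors [3], [7]. Quantized second-order methods reduce the dependence on $\kappa$ under further assumptions [8].

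Several of our ingredients are borrowed. Differential quantization predates [1]; see [9] for gradients and [10] for iterates. Updating a point together with dual variables that sum to zero, using inequalities supplied by individual terms, is the principle of projective splitting [11]. The relative-entropy analysis of (4) is that of exponential weights [14]. Lemma 2 is akin to the unbiased half-space mechanisms of local privacy [15].

Our contributions are the following.

- We prove a local inequality, valid for every convex cost, in which both a predictable slope and a jump in slope yield progress proportional to the activity (Lemma 3).
- We weight the predictors so that only $O(dL)$ vector messages are needed in expectation, however large $N$ is (Lemma 4).
- We determine the bit complexity of (1) up to a constant factor when the agents are numerous (Corollary 1).

## IV. Accuracy and bit complexity analysis

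### A. Modeling assumptions

**Assumption 1 (Costs).** *The set $\mathcal W$ is a public, nonempty, closed convex subset of the unit ball. Each $J_k$ is convex and $1$-Lipschitz on $\mathcal W$. The accuracy satisfies $0<\varepsilon\le1/2$.*

**Assumption 2 (Communication).** *Agents have shared and private randomness and unlimited local computation. Every transmitted bit is received by all agents and is counted once. The next speaker, the decision to stop and the output are determined by the transcript and the shared randomness.*

Other radii and Lipschitz constants amount to rescaling $\varepsilon$.

### B. Network potential recursion

Introduce the errors and the two-piece function

$$
a=w^o-\bar w,\qquad b_k=g_k^o-\bar g_k,\qquad\psi_k(y)=\max\{\langle g_k^-,y\rangle,\langle g_k^+,y\rangle\}.
$$

By (7),

$$
b_k\in\partial h_k(a),\qquad\sum_kb_k=-r.\tag{13}
$$

**Lemma 3 (Local inequality).** *In every state and for every $k$,*

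$$
\Big(\psi_k(a)-\psi_k[p]\Big)+\frac{3\langle v_k^-,b_k\rangle+\|b_k\|_*-s_k}{4}\le\langle a,b_k\rangle-\frac{m_k}4.\tag{14}
$$

*Proof.* See Appendix A. ∎

The two terms on the left are the first-order effects of a long step and of a short step. Neither has a definite sign, and no agent knows $\langle a,b_k\rangle$. By (13), however, these inner products sum to $-\langle a,r\rangle$, and the multiples of $r$ included in the long messages cancel that sum.

Let $U_0$ be uniform on the Euclidean ball of radius $\delta$ around $w^o$. Let $U_k$ be uniform on the ball of radius $\delta$ around $g_k^o$. We track

$$
\Psi=W\,D(U_0\Vert p)+\sum_{k=1}^ND(U_k\Vert q_k)\ \ge0.
$$

Since $N\le W$, its initial value satisfies

$$
\Psi_0=(W+N)\,d\ln(2/\delta)\le WK/16.\tag{15}
$$

Assign a *charge* of $W$ to a long step and of $1$ to any other step.

**Lemma 4 (Potential recursion).** *Consider a state in which the strategy does not stop and $D(U_0\Vert p)\le K$. Conditionally on this state, the next step satisfies*

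$$
\mathbb E\,\Psi^+\le\Psi-\frac\mu{32}\,\mathbb E[\text{charge}].\tag{16}
$$

*Proof.* See Appendix A. ∎

### C. Achievable bit budget

**Theorem 1 (Accuracy and bit budget).** *Under Assumptions 1 and 2, there is an absolute constant $C$ with the following property. Run the strategy of Sec. III, and abort it once*

$$
C\,dL\,(N+d\log_2d+L)\tag{17}
$$

*bits have been sent. For all costs $J_1,\dots,J_N$, with probability at least $3/4$, the strategy outputs $w\in\mathcal W$ with $J(w)-J(w^o)\le\varepsilon$.*

*Proof.* See Appendix B. ∎

### D. Optimality

The converse is essentially that of [3], where it is stated for point-to-point links. We include a short proof to confirm that it holds when listening is free.

**Theorem 2 (Converse, after [3]).** *Let $\mathcal W$ be the unit ball and let $\varepsilon\le(4Nd)^{-4}$. Under Assumptions 1 and 2, every protocol that solves (1) to accuracy $\varepsilon$ with probability at least $3/4$ sends at least $\frac1{16}Nd\log_2(1/\varepsilon)$ bits in expectation on some input.*

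*Proof.* See Appendix C. ∎

**Corollary 1 (Bit complexity with many agents).** *If $N\ge d\log_2d$ and $2^{-N}\le\varepsilon\le(4Nd)^{-4}$, the randomized broadcast complexity of (1) on the unit ball is*

$$\Theta\big(Nd\log(1/\varepsilon)\big).$$

*Proof.* In this range, $L\le\frac54\log_2(1/\varepsilon)\le\frac54N$. Hence (17) matches Theorem 2. ∎

## V. Theorems 1 and 2: interpretation and scope

First, the instances in Theorem 2 only ask for an average. In the range of Corollary 1, arbitrary convex costs are therefore no harder than averaging, up to a constant factor. The average agent sends, over the whole run, about as many bits as it would need to write down the solution once.

Second, for costs with full support and $L\le N+d\log_2d$, the bound (17) improves on that of [4] by a factor of order $\min\{N,d\log d\}$. The bound of [4] can be smaller when each cost depends on few coordinates.

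Third, conditioning enters only through a logarithm. If $J$ is $\nu$-strongly convex, the choice $\varepsilon=\nu\rho^2/2$ locates $w^o$ within distance $\rho$. Thus, in the broadcast model with many agents, the threshold identified in [3] is attained with no polynomial dependence on the condition number.

Fourth, the failure probability can be reduced to any $\alpha>0$ with $O(\log(1/\alpha))$ independent runs at accuracy $\varepsilon/2$. To select among the outputs, each agent sends the difference between its cost at each output and at the first one, to precision $\varepsilon/4$. This takes $O(NL)$ bits per run.

Finally, the result concerns communication only. The strategy uses shared randomness and maximizes convex functions over ellipsoids, so we do not claim computational efficiency. The method of [4], in contrast, accesses the costs through subgradients. We prove no lower bound for the terms of (17) that do not grow with $N$. We also make no claim for the point-to-point model of [3], in which received bits are charged as well.

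## VI. Conclusion

We considered the number of bits that $N$ agents must broadcast to minimize a sum of general convex costs. One-bit corrections to public subgradient predictors, together with $O(dL)$ vector messages, replace the product $Nd^2$ in the previous bound by the sum $Nd+d^2$, up to logarithmic factors. In the range of Corollary 1, the resulting cost is optimal up to an absolute constant.

## Appendix A: Potential analysis

**Proof of Lemma 3.** We drop the index $k$ and write $h^\pm=h(v^\pm)$. The subgradient inequality at $v^-$, together with (10), gives for all $y\in\mathbb R^d$

$$
h(y)\ge h^-+e+\langle g^-,y\rangle.\tag{18}
$$

The subgradient inequality at $v^+$, followed by (18) evaluated at $v^+$, gives

$$
\begin{aligned}
h(y)&\ge h^++\langle g^+,y-v^+\rangle\\
&\ge h^-+e+\langle g^+,y\rangle-\langle g^+-g^-,v^+\rangle\\
&\ge h^-+e-j+\langle g^+,y\rangle.
\end{aligned}
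$$

Combining this with (18), we obtain

$$
h(a)\ge h^-+e-j+\psi(a).\tag{19}
$$

The oscillation of $h$ on the unit ball of $\|\cdot\|$ satisfies

$$
h^+-h^-\le\langle g^+,v^+-v^-\rangle\le2\|g^+\|_*\le2(e+j).\tag{20}
$$

Since $b\in\partial h(a)$, every $u$ satisfies

$$\langle a,b\rangle\ge h(a)-h(u)+\langle u,b\rangle.$$

Use this inequality with weight $3/4$ at $u=v^-$. Use it with weight $1/4$ at a point $u$ for which $\|u\|\le1$ and $\langle u,b\rangle=\|b\|_*$; at this point $h(u)\le h^+$. By (19) and (20),

$$
\begin{aligned}
\langle a,b\rangle&\ge h(a)-h^--\frac{h^+-h^-}4+\frac{3\langle v^-,b\rangle+\|b\|_*}4\\
&\ge\psi(a)+\frac e2-\frac{3j}2+\frac{3\langle v^-,b\rangle+\|b\|_*}4.
\end{aligned}\tag{21}
$$

Now write

$$
\psi(y)=\langle g^-,y\rangle+\langle g^+-g^-,y\rangle_+.\tag{22}
$$

Under $p$, the vector $y=w-\bar w$ has mean zero, and $\langle g^+-g^-,y\rangle$ has standard deviation $16j$ by (9). Hence (3) gives $\psi[p]\ge2j$.

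Restore the index $k$ and subtract $\psi_k[p]+s_k/4$ from both sides of (21). The left side of (14) is then at most

$$
\langle a,b_k\rangle-\frac{e_k+j_k}2-\frac{s_k}4\le\langle a,b_k\rangle-\frac{m_k}4.\qquad\blacksquare
$$

**Proof of Lemma 4.** We proceed in four parts.

*1) Admissibility.* The mean of the symmetrized penalty is at most $1$ for (12a). For (12b), it is at most $(6\sqrt2c+1)/4$, by (6) and the second-moment consequence of (2).

A long step occurs only when $\|r\|_*\le s$. Then $|\hat z^\pm|\le|z^\pm|\le1$ by (11). Since $B^{-1}(w-\bar w)$ has covariance $256I$ under $p$, the symmetrization of (12c) has mean at most $32$.

All three penalties are thus admissible for every outcome of the randomness.

*2) Distance to the minimizer.* We have $\mathbb E_p\|w-\bar w\|\le16\sqrt d$. Combine (2) with the variational inequality $\mathbb E_U\phi\le D(U\Vert p)+\ln\mathbb E_pe^\phi$. Whenever $D(U_0\Vert p)\le K$, this yields

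$$
\|a\|\le\mathbb E_{U_0}\|w-\bar w\|\le16c\sqrt d\,(K+\ln2)\le R.\tag{23}
$$

*3) Rule 1.* By (13), the average of $\theta[U_k]-\theta[q_k]$ over the choice of $k$ is

$$
\sum_k\frac{s_k}s\cdot\frac{\langle u,b_k\rangle}{s_k}=-\frac{\|r\|_*}s<-1.
$$

The charge is $1$, so (16) follows from Lemma 1.

*4) Rule 3.* In this case $m>48N\delta$.

Let $X_k$ be the value of $\theta[U_k]-\theta[q_k]$ for a short step by agent $k$, averaged over the quantizer. Unbiasedness and the bound $\mathbb E_{U_k}\|g-\bar g_k\|_*\le\|b_k\|_*+\delta$ give

$$
s_kX_k\le\frac{3\langle v_k^-,b_k\rangle+\|b_k\|_*-s_k}4+\delta.\tag{24}
$$

Let $Y_k$ be the value of $\theta[U_0]-\theta[p]$ for a long step by agent $k$. Without rounding, the penalty (12c) would equal

$$\frac{\psi_k(y)+(s_k/s)\langle r,y\rangle}{m_k}.$$

Rounding changes it by at most $\|y\|/(32R)$. By (23), it changes $Y_k$ by at most $(R+16\sqrt d)/(32R)\le1/16$.

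The linear parts of the penalty average exactly under $U_0$. The nonlinear part in (22) is $2$-Lipschitz in the Euclidean norm, because $g_k^+-g_k^-$ is a difference of two subgradients of $f_k$. Therefore

$$
m_kY_k\le\psi_k(a)-\psi_k[p]+\frac{s_k}s\langle r,a\rangle+2\delta+\frac{m_k}{16}.\tag{25}
$$

Add (24) and (25), apply Lemma 3, and sum over $k$:

$$
\sum_k(s_kX_k+m_kY_k)\le\Big\langle a,\ \sum_kb_k+r\Big\rangle-\frac{3m}{16}+3N\delta\le-\frac m8.
$$

The inner product vanishes by (13).

The weight $W$ in $\Psi$ cancels the factor $1/W$ in the probability of a long step. Lemma 1 and $s\le m$ then give

$$
\mathbb E\Psi^+-\Psi\le\frac\mu Z\Big(-\frac m8+\frac{s+m}{32}\Big)\le-\frac{\mu m}{16Z}.
$$

The expected charge is $(s+m)/Z\le2m/Z$, which proves (16). ∎

## Appendix B: Accuracy and bit budget

**Termination.** Fix the costs. Rules 1–3 define a Markov chain with finitely many transitions from each state. Let $\tau$ be the first time at which either the strategy stops or $D(U_0\Vert p)>K$. This time is used only in the analysis. Let $G$ be the total charge up to $\tau$.

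By Lemma 4, $\Psi$ plus $\mu/32$ times the accumulated charge is a nonnegative supermartingale up to $\tau$. Every step has charge at least $1$, so $\tau$ is finite almost surely. Fatou's lemma and (15) give

$$
\mathbb E\Psi_\tau+\frac\mu{32}\mathbb EG\le\frac{WK}{16}.
$$

Since $\ln(2/\delta)=O(L)$, we obtain

$$
\mathbb EG=O(WdL),\qquad\mathbb P\big[D(U_0\Vert p)>K\text{ at time }\tau\big]\le\frac1{16}.\tag{26}
$$

**Accuracy.** Suppose that the strategy stops at $\tau$ with $D(U_0\Vert p)\le K$. Then $\|r\|_*\le s$ and $m\le48N^2\delta$, and $\|a\|\le R$ by (23). From (18) and (20),

$$h_k(0)-h_k(a)\le e_k+2j_k+e_k\|a\|.$$

It follows that

$$
F(\bar w)-F(w^o)=\sum_k\big(h_k(0)-h_k(a)\big)-\langle r,a\rangle\le m(2+R).
$$

Using $f_k(\bar w)\ge J_k(\Pi\bar w)$ and $\delta\ln(2/\delta)\le2\sqrt\delta$, we conclude that

$$
J(\Pi\bar w)-J(w^o)\le48N\delta(2+R)=O\big(Nd^{3/2}\sqrt\delta\big).
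$$

This is at most $\varepsilon$ when $C_1$ in (8) is large enough.

**Exactness of the schedule.** Condition on the steps retained so far, and suppose that Rule 3 applies. The probability that some agent objects to the next tentative step is

$$\frac{m/(Ws)}{1+m/(Ws)}=\frac m{WZ}.$$

This event is independent of the randomness used in that tentative step. A short step by agent $k$ is therefore retained with probability $(s/Z)(s_k/s)=s_k/Z$, and its quantizer has the correct law.

After an objection, the rejection sampler selects agent $k$ with probability $m_k/m$. A long step by agent $k$ thus has probability $m_k/(WZ)$. Discarded steps have no effect on the subsequent state or randomness. Hence the retained steps have the law of the chain analyzed above.

**Bit count.** Parts (a) and (b) of a frame use at most $5N$ bits. There are $N$ initial flags, at most two bits per tentative step, and at most $2N$ bits for the counter.

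Before a long step, $\delta<\max_km_k<2$. The doubling scan therefore uses $N+O(L)$ bits and ends with $\hat m\le2\max_km_k$. Each trial of the sampler then succeeds with probability at least $1/(2N)$, so the sampler uses at most $2N$ bits in expectation.

The vectors $\hat z^\pm$ have coordinates in $[-1,1]$ on a grid of spacing $1/(32R\sqrt d)$. Since $R=O(d^{3/2}L)$, they take $O(d\log(2dL))$ bits. This is $O(d\log d+L)$, because $d\ln(L/d)\le L$. A long step thus costs $O(W)$ bits in conditional expectation.

The predictor $p$ changes only at long steps, and a long step ends its frame. Hence $\tau$ is reached at the end of a frame, possibly followed by one empty frame in which the flags reveal that Rule 2 applies. Every frame but the last either retains $N$ steps or contains a long step.

The expected number of bits sent in these frames is therefore $O(\mathbb EG+N)$, which is $O(WdL)$ by (26). By Markov's inequality, it exceeds (17) with probability at most $1/16$ when $C$ is large enough. Together with (26), the strategy fails with probability at most $1/8$. ∎

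## Appendix C: Converse

Let $\mathcal X$ be a maximal subset of the unit ball with pairwise distances greater than $4N\sqrt\varepsilon$. Comparing volumes and using $4N\le\varepsilon^{-1/4}$, we find

$$
\log_2|\mathcal X|\ge\frac d4\log_2\frac1\varepsilon\ge2.
$$

Draw $x_1,\dots,x_N$ independently and uniformly from $\mathcal X$, and set $J_k(w)=|w-x_k|^2/4$. These costs satisfy Assumption 1. An $\varepsilon$-minimizer lies within distance $2\sqrt\varepsilon$ of the average of the $x_k$. Together with $\{x_\ell\}_{\ell\ne k}$, it locates $x_k$ within $2N\sqrt\varepsilon$, and so determines $x_k$.

Let $\Omega_k$ collect the shared randomness and the inputs and private randomness of all agents other than $k$. It is independent of $x_k$. Let $\sigma_k$ be the string of bits sent by agent $k$.

Given $\Omega_k$, the string $\sigma_k$ determines the whole run, including its end and its output. Its possible values therefore form a prefix-free set. With entropies in bits, the source coding bound and Fano's inequality give

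$$
\mathbb E[\text{length of }\sigma_k]\ge H(\sigma_k\mid\Omega_k)\ge I(x_k;\sigma_k\mid\Omega_k)\ge\tfrac34\log_2|\mathcal X|-1\ge\tfrac14\log_2|\mathcal X|.
$$

Summing over $k$ proves the bound on average over the inputs, and hence for some input. ∎
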